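\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thurstonthm}{Thurston's Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\FF}{\mathbb F}
\newcommand{\riem}{\hat{\mathbb C}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\Push}{Push}
\DeclareMathOperator{\PMCG}{PMCG}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\inc}{inc}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Undecidability of the twisting problem]{Undecidability of the twisting problem and of geometrization in families of Thurston maps}
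\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Hubbard's twisted rabbit problem, posed for general rational maps, is algorithmically unsolvable. Given postcritically finite rational maps $f$, $g$ and a Dehn twist $T$, one cannot decide whether $T^n\circ f$ is Thurston equivalent to $g$ for some $n$. Nor can one decide whether all the maps $T^n\circ f$ are equivalent to rational maps. Both statements hold for hyperbolic maps with four postcritical points. They follow from a universality theorem: the sets of $3$-adic valuations of the exponents $n$ which arise in either problem are exactly the recursively enumerable sets.
\end{abstract}

\maketitle

\section{Introduction}

A Thurston map is a branched self-covering of the $2$-sphere whose critical points all have finite orbits. Up to Thurston equivalence it is a finite combinatorial object, so one may ask which questions about it can be answered by a machine. The simplest infinite families of Thurston maps are obtained from one map $f$ by composing it with the powers of a Dehn twist $T_\delta$. The \emph{twisting problem} asks for the equivalence class of $T_\delta^n\circ f$ as a function of $n$. In particular, it asks which classes occur, and whether all of them are \emph{geometrizable}, that is, contain a rational map.

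Let us recall what is known. For an individual map the basic questions have been settled. Thurston \cite{DH} characterized the geometrizable maps by the absence of an obstruction, and Bonnot, Braverman and Yampolsky \cite{BBY} showed that this condition is decidable. Selinger and Yampolsky \cite{SY} made the canonical geometrization of an obstructed map constructive, and decided Thurston equivalence when all of its pieces have hyperbolic orbifolds. Decidability in general was proved by Bartholdi and Dudko \cite{BD} and by Rafi, Selinger and Yampolsky \cite{RSY}. The last step of the algorithm in \cite{SY} is itself a twisting problem. The curves there form an invariant multicurve, and the infinitely many twists are handled at once by solving a linear equation.

For a curve which is not invariant, the twisting problem was posed by Hubbard, with $f$ the Douady rabbit. Bartholdi and Nekrashevych \cite{BN} solved this case: the answer is read off the $4$-adic digits of $n$. Solutions for other polynomials followed in \cite{BLMW,LW,MW}, and for various rational maps in \cite{Lo,KL,HP}. There are also general reasons to expect a simple answer. For non-Latt\`es rational maps with four postcritical points, the pullback of curves has a finite global attractor \cite{BDP}. For homeomorphisms the corresponding theory is complete: if $f$ is pseudo-Anosov, then so is $T_\delta^n\circ f$, except for at most seven consecutive values of $n$ \cite{LM,Fa}.

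We prove that the general twisting problem has no algorithmic solution. Let $\mathcal R_4$ denote the class of hyperbolic rational maps with exactly four postcritical points. With fewer points there are no non-trivial twists.

\medskip\noindent
{\bf Main Theorem I.} {\it There is no algorithm which, given $f,g\in\mathcal R_4$ and a curve $\delta$, decides whether $T_\delta^n\circ f$ is Thurston equivalent to $g$ for some $n\in\ZZ$. This remains true if all the maps $T_\delta^n\circ f$ are known to be geometrizable.}

\medskip\noindent
Thurston's criterion cannot be checked along a twist family either:

\medskip\noindent
{\bf Main Theorem II.} {\it There is no algorithm which, given $f\in\mathcal R_4$ and a curve $\delta$, decides whether $T_\delta^n\circ f$ is geometrizable for every $n\in\ZZ$.}

\medskip\noindent
Both statements come from an exact description of what a twist family can compute. We write $\simeq$ for Thurston equivalence, $\ord_p$ for the $p$-adic valuation, and $\NN=\{0,1,2,\dots\}$.

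\medskip\noindent
{\bf Main Theorem III.} {\it For a set $E\subset\NN$ the following are equivalent:
\begin{enumerate}
\item[(a)] $E$ is recursively enumerable;
\item[(b)] $E=\{\ord_3 n: n\ne0,\ T_\delta^n\circ f\simeq g\}$ for some $f,g\in\mathcal R_4$ and some $\delta$;
\item[(c)] $E=\{\ord_3 n: n\neq 0,\ T_\delta^n\circ f\text{ is obstructed}\}$ for some $f\in\mathcal R_4$ and some $\delta$.
\end{enumerate}
The maps and the curve can be computed from an algorithm which enumerates $E$.}

\medskip\noindent
We know of no earlier undecidability result for the twisting problem. Our maps are not polynomials; that case is discussed in the last section.

In the proof, two preimages of a marked point travel along a planar graph as the twist is lifted. Each lift multiplies the exponent by a rational number, which depends on the location of the two points, and the location depends in turn on residues of the earlier exponents. The reduction of a twist by repeated lifting is the method of \cite{BN}, and we phrase it in terms of a correspondence on moduli space, as in \cite{BN,Ko}. Composing a Belyi map with an auxiliary covering is a device found in \cite{BEKP,DKM}. The idea of computing with residue-dependent multiplications is Conway's \cite{Co}, and the loops with entry conditions in Section \ref{s:arith} come from reversible computation \cite{Be,Mo}.

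\section{Geometric preliminaries}

\subsection*{The Mapping Class Group of a sphere with four punctures}
Put $\cM=\riem\setminus\{0,1,\infty\}$. For $t\in\cM$ let $P_t=\{0,1,\infty,t\}$, and let $P=P_{1/2}$. If $p$ is a path in $\cM$ from $t$ to $t'$, then
$$\Push(p):(\riem,P_t)\to(\riem,P_{t'})$$
denotes the end of an isotopy which starts at the identity, fixes $0,1,\infty$, and drags $t$ along $p$. Paths are multiplied from left to right, so $\Push(pp')=\Push(p')\circ\Push(p)$.

The group $G=\pi_1(\cM,1/2)$ is freely generated by the counterclockwise circles
$$a:\ |t|=1/2,\qquad b:\ |t-1|=1/2 .$$
We write $|w|$ for the length of $w\in G$ in these generators. The loop $c=(ab)^{-1}$ surrounds $\infty$. By a \emph{curve} we mean an essential non-peripheral simple closed curve in the punctured sphere, up to isotopy. The following is a case of the Birman exact sequence (see \cite{FM}); it also fixes our convention for the direction of a twist.

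\begin{proposition}\label{p:birman}
$\Push$ is an anti-isomorphism of $G$ onto the pure Mapping Class Group $\PMCG(\riem,P)$. The Dehn twists around curves are exactly the images of the conjugates of $a$, $b$ and $c$.
\end{proposition}

\subsection*{The word of a path}
Cut $\cM$ along the rays $(-\infty,0)$ and $(1,\infty)$. What remains is simply connected. For $t$ off the cuts, let $r_t$ be a path from $1/2$ to $t$ which avoids them. The \emph{word} of a path $p$ from $t$ to $t'$ is $r_tpr_{t'}^{-1}\in G$. It is spelled by recording $a^{\pm1}$ at each crossing of the first cut and $b^{\pm1}$ at each crossing of the second.

We will produce paths in $\cM$ by means of the map
$$\rho:(\CC\setminus\ZZ)/4\ZZ\to\cM,\qquad \rho(\zeta)=\frac1{\cos(\pi\zeta/2)}.$$
The word of a path in the $\zeta$-cylinder means the word of its image. Let $L$ be the line $\Re\zeta=2$.

\begin{lemma}\label{l:words}
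Consider paths whose endpoints lie neither on the real axis nor on $L$.
\begin{enumerate}
\item[(a)] Letters are recorded only at crossings of the real axis and of $L$.
\item[(b)] A path in the upper half of the cylinder has word $a^j$, where $j$ is the algebraic number of its crossings of $L$ from left to right.
\item[(c)] A path in the strip $|\Re\zeta|<1$ has a power of $b$ as its word. A counterclockwise loop around $0$ has word $b^2$.
\item[(d)] A path in a strip $j<\Re\zeta<j+1$ with $j\in\ZZ$, or in the strip $1<\Re\zeta<3$, has a word of length at most $1$. If it is closed, its word is trivial.
\item[(e)] A small counterclockwise loop around an odd integer has a word conjugate to $c$. A closed path in the upper or lower half of the cylinder, along which $\Re\zeta$ changes by $4j$, has a word conjugate to $a^{\pm j}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The preimage of $(1,\infty)$ is $(-1,0)\cup(0,1)$, and the preimage of $(-\infty,0)$ is $\bigl((1,3)\cup L\bigr)\setminus\{2\}$. The function $\rho$ is even, it has simple poles at the odd integers, and
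$$\rho(\zeta)\sim2e^{i\pi\zeta/2}\ \text{ as }\Im\zeta\to+\infty,\qquad \rho(\zeta)-1\sim\pi^2\zeta^2/8\ \text{ as }\zeta\to0 .$$
This gives (a), (b), (c) and (e). A strip between consecutive integers is simply connected and meets the preimage of the cuts in one segment. The strip $1<\Re\zeta<3$ is mapped into the left half-plane, which is simply connected and meets the cuts in one ray. In both cases successive letters cancel, which gives (d).
\end{proof}

\subsection*{Branched covers given by disks}
A \emph{configuration} in an oriented sphere $S$ is a finite family of closed Jordan disks, colored black and white, with the following properties. Disks of the same color are disjoint. Disks of different colors meet in at most finitely many points, all on their boundaries; we call these points \emph{positions}. The union of the disks is connected. Its complementary components are the \emph{faces}.

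The \emph{degree} of a disk is the number of positions on its boundary. The boundary of a face consists of black and white arcs in alternation, and its degree is the number of black arcs. A disk of degree $1$ is a \emph{leaf}.

A configuration is a thickened dessin d'enfant, and so defines an orientation-preserving branched cover $h:S\to\riem$ with critical values in $\{0,1,\infty\}$ (see \cite{LZ}). The black disks form the preimage of $\{|t|\le1/2\}$, the white disks form the preimage of $\{|t-1|\le1/2\}$, and the positions form $h^{-1}(1/2)$. Each black disk, white disk, or face contains one preimage of $0$, $1$, or $\infty$ respectively, its \emph{center}. The local degree of $h$ at the center is the degree defined above. A lift of $a$ runs counterclockwise along the boundary of a black disk from one position to the next, and a lift of $b$ does the same on a white disk. We are free to prescribe the centers and the parametrizations of these lifts.

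\section{Thurston maps}

\subsection*{Thurston equivalence}
A Thurston map $f:S^2\to S^2$ is an orientation-preserving branched cover of degree at least $2$ whose postcritical set $P_f$, the union of the forward orbits of the critical values, is finite. We write $f\simeq g$ if $\phi_0\circ f=g\circ\phi_1$ for orientation-preserving homeomorphisms $\phi_0,\phi_1:(S^2,P_f)\to(S^2,P_g)$ which are isotopic relative to $P_f$. In that case $T_\delta^n\circ f\simeq T_{\phi_0(\delta)}^n\circ g$. Note also that $T_\delta^n\circ f$ is conjugate to $f\circ T_\delta^n$.

All our maps have four postcritical points and a periodic critical point. The orbifold of such a map is hyperbolic.

\subsection*{Invariant curves}
Let $\#P_f=4$ and let $\alpha$ be a curve. The essential non-peripheral components of $f^{-1}(\alpha)$ are disjoint, so they are isotopic to a single curve $\alpha'$. If they cover $\alpha$ with degrees $d_1,\dots,d_k$, then the \emph{multiplier} of $\alpha$ is $\lambda(\alpha)=\sum1/d_i$. It is zero if there are no such components. We call $\alpha$ \emph{invariant} if $\lambda(\alpha)>0$ and $\alpha'=\alpha$. Thurston equivalences preserve invariant curves and their multipliers. With four points, the theorem of \cite{DH} reads:

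\begin{thurstonthm}
A Thurston map with four postcritical points and hyperbolic orbifold is equivalent to a rational map if and only if it has no invariant curve of multiplier at least $1$.
\end{thurstonthm}

A map which has such a curve is \emph{obstructed}. If $N$ is divisible by the degrees of all the components of $f^{-1}(\alpha)$, then, up to isotopy,
\begin{equation}\label{e:lifttwist}
T_\alpha^N\circ f=f\circ T_{\alpha'}^{\lambda(\alpha)N}
\end{equation}
(see \cite{Pi}). A pure mapping class has at most one lift which fixes $P_f$ pointwise. Indeed, two such lifts differ by a deck transformation of $f$ with four fixed points, and a deck transformation is conjugate to a M\"obius map.

\subsection*{Algorithmic preliminaries}
As in \cite{BBY,SY}, a Thurston map is given to an algorithm as a piecewise linear (PL) branched cover, and a curve as a polygon. A rational map is given by a PL map in its equivalence class. We quote two results.

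\begin{theorem}[\cite{BBY}]\label{t:bby}
There is an algorithm which decides whether a PL Thurston map with hyperbolic orbifold is equivalent to a rational map, and, if it is, whether it is equivalent to a second given Thurston map.
\end{theorem}

\begin{theorem}[Davis, Putnam, Robinson, Matiyasevich; see \cite{Ma}]\label{t:dprm}
From an algorithm which enumerates a set $E\subset\NN$ one can compute a polynomial $R\in\ZZ[x_1,\dots,x_l]$ such that $E$ is the set of first coordinates of the zeros of $R$ in $\NN^l$.
\end{theorem}

\section{Diophantine equations and an iteration of Collatz type}\label{s:arith}

Suppose we are given the following \emph{data}:
\begin{itemize}
\item an integer $Q\geq15$, a prime $q$ dividing $Q$, and an integer $0<m_\infty<q$;
\item a set $\Sigma\subset\ZZ/Q$ of \emph{sites}, containing $0$ and a \emph{final site} $s_\infty\ne0$;
\item a positive rational number $\nu_s$ for each site, with $\nu_{s_\infty}=1/q$.
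\end{itemize}
Let $u>2\max\nu_s$ be an integer with $u\equiv-1\pmod Q$. The procedure $\cP$ takes an integer $n$ as input, sets $s:=0$, and acts as follows.

\begin{enumerate}
\item If $n=0$ or $u\nmid n$, {\bf reject}. Otherwise set $m:=n/u$ and $s:=s+m \bmod Q$.
\item If $s\notin\Sigma$, {\bf reject}.
\item If $s=s_\infty$ and $m\equiv m_\infty\pmod q$, {\bf accept}.
\item If $\nu_sm\notin\ZZ$, {\bf reject}. Otherwise set $n:=2\nu_sm$ and go to (1).
\end{enumerate}

It always halts, since $|n|$ decreases. We will see in Section \ref{s:class} that lifting a Dehn twist carries out exactly these steps. The goal of the present section is:

\begin{theorem}\label{t:arith}
From an algorithm which enumerates $E\subset\NN$ one can compute data such that, for every $u$ as above,
$$E=\{\ord_3n:\ \cP\text{ accepts }n\}.$$
\end{theorem}

\subsection{Programs}
Each round of $\cP$ is an injective map on pairs $(s,n)$. For this reason we use a reversible kind of counter machine.

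\begin{definition}
A \emph{program} with $k$ counters is a finite directed graph in which no edge joins a vertex to itself. Its vertices are called \emph{switches} and its edges \emph{operations}. There are two additional operations: $e_0$, which has only a target, and $e_\infty$, which has only a source. Every operation has an increment $\inc(e)\in\ZZ^k$, which is zero for $e_0$ and $e_\infty$. For some pairs $(v,Z)$, where $v$ is a switch and $Z\subset\{1,\dots,k\}$, one \emph{rule} $(e^-,e^+)$ is given, where $e^-$ enters $v$ and $e^+$ leaves $v$.

A run starts on $e_0$ with a vector $x\in\NN^k$. Traversing $e$ adds $\inc(e)$ to $x$, and the run fails if a coordinate becomes negative. On arriving at $v$ along $e$, put $Z=\{i:x_i=0\}$. If $(v,Z)$ has a rule and $e^-=e$, the run continues along $e^+$; otherwise it fails. The initial vector is \emph{accepted} if the run reaches $e_\infty$.
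\end{definition}

\begin{lemma}\label{l:program}
From an algorithm which enumerates $E$ one can compute a program such that $E$ is the set of first coordinates of the accepted vectors.
\end{lemma}

\begin{proof}
Take the equation of Theorem \ref{t:dprm}. By adding copies $x'$ of the variables, together with the equations $x'-x=0$, we turn it into a system in which all monomials are square-free. We use one counter for each variable, and some further \emph{work} counters.

Programs are concatenated by identifying $e_\infty$ of one with $e_0$ of the next. Two switches joined by one operation, with rules for all $Z$, add a given vector to $x$. One switch, with rules only for those $Z$ which contain a given set, checks that the counters in this set vanish.

Next we build a loop. Let $B$ be a program which does not involve the counters $i\neq j$. Let $B'$ subtract $1$ from $x_i$, add $1$ to $x_j$, and then execute $B$. Attach both ends of $B'$ to a new switch $v$, and give $v$ new operations $e_0$ and $e_\infty$. The rule at $(v,Z)$ is:
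\begin{itemize}
\item $e^-=e_0$ if $j\in Z$, and $e^-$ is the last operation of $B'$ otherwise;
\item $e^+=e_\infty$ if $i\in Z$, and $e^+$ is the first operation of $B'$ otherwise.
\end{itemize}
If $x_j=0$ at the start, this program executes $B$ exactly $x_i$ times, unless $B$ fails, and exchanges $x_i$ with $x_j$. A second such loop, with $i$ and $j$ interchanged and with no $B$, restores both counters. By nesting these double loops, each with its own work counter $j$, we can add any square-free monomial to a work counter, or subtract it.

The required program first checks that all work counters vanish. Then, for each equation, it adds the positive terms to a work counter, subtracts the negative terms, and checks that the result is zero. It accepts exactly the solutions of the system, extended by zeros.
\end{proof}

\subsection{Proof of Theorem \ref{t:arith}}
Fix the program of Lemma \ref{l:program}. Let $p_1=3,p_2,\dots,p_k$ be distinct odd primes, and let $\Pi$ be their product. The counters will be the valuations $\ord_{p_i}m$.

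We refer to switches and operations together as \emph{nodes}. Choose a prime $q\nmid2\Pi$ and an injective map $\kappa$ from the nodes to $\FF_q$, with $\kappa(e_0)=0$, such that
\begin{equation}\label{e:generic}
\bigl(\kappa(y'')-\kappa(y)\bigr)\bigl(\kappa(y)-\kappa(y^-)\bigr)\ne\bigl(\kappa(y^+)-\kappa(y)\bigr)\bigl(\kappa(y)-\kappa(y')\bigr)
\end{equation}
whenever $y^-,y,y^+$ are distinct nodes, $y'\notin\{y^-,y\}$, and $y''$ is any node. This is possible for large $q$. Indeed, regard the differences $\kappa(\cdot)-\kappa(y)$ as independent variables. The right-hand side is a non-zero polynomial which does not involve $\kappa(y^-)-\kappa(y)$, and the left-hand side is divisible by this variable. So we only have to avoid the zeros of finitely many non-zero translation-invariant polynomials.

Put $Q=q\Pi$ and identify $\ZZ/Q$ with $\FF_q\times\ZZ/\Pi$. The sites are the following.
\begin{itemize}
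\item An operation $e$ has the single site $(\kappa(e),0)$. The site of $e_0$ is $0$, and the site of $e_\infty$ is $s_\infty$.
\item A switch $v$ has the site $(\kappa(v),r)$ for each $r$ such that the pair $(v,\{i:p_i\nmid r\})$ has a rule.
\end{itemize}
Every site $s\ne0,s_\infty$ determines three distinct nodes $y^-,y,y^+$. For an operation these are its source, the operation itself, and its target. For a site of a switch $v$ they are $e^-,v,e^+$, taken from the corresponding rule.

At a site of a switch, let $\nu_s$ be a positive integer with $2\nu_s\equiv1\pmod\Pi$. At the site of an operation $e\neq e_0,e_\infty$, let $\nu_s$ be $\prod p_i^{\inc(e)_i}$ times a positive integer prime to $\Pi$. In both cases the Chinese Remainder Theorem allows us to require that
\begin{equation}\label{e:steer}
-2\nu_s=\frac{\kappa(y^+)-\kappa(y)}{\kappa(y)-\kappa(y^-)}\quad\text{in }\FF_q .
\end{equation}
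Finally, put $\nu_0=1$ and $\nu_{s_\infty}=1/q$, and let $m_\infty$ represent $\kappa(e_\infty)-\kappa(v)$, where $v$ is the source of $e_\infty$.

Denote the successive values of $m$ and $s$ in $\cP$ by $m_1,m_2,\dots$ and $s_1,s_2,\dots$, and put $s_0=0$. Then
\begin{equation}\label{e:rec}
m_1=n/u,\qquad s_j=s_{j-1}+m_j,\qquad m_{j+1}=2\nu_{s_j}m_j/u .
\end{equation}

\emph{Suppose that $\cP$ accepts $n$, in round $N$.} Let $y_j$ be the node of $s_j$. If $y_1=e_0$, then $Q$ divides $m_1$, hence every $m_j$, and $s$ never leaves $0$. So $y_1\ne e_0$.

Let $1\le j<N$ and assume that $y_j\notin\{y_{j-1},e_0\}$. Then $m_j\equiv\kappa(y_j)-\kappa(y_{j-1})\not\equiv0\pmod q$. Hence $s_j\ne s_\infty$, since otherwise $\cP$ would stop in round $j$. Let $y^\pm$ be the nodes determined by $s_j$. As $u\equiv-1\pmod q$, formulas \eqref{e:steer} and \eqref{e:rec} give
$$\kappa(y_{j+1})-\kappa(y_j)=\frac{\kappa(y^+)-\kappa(y_j)}{\kappa(y_j)-\kappa(y^-)}\,\bigl(\kappa(y_j)-\kappa(y_{j-1})\bigr).$$
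By \eqref{e:generic} this forces $y_{j-1}=y^-$, and then $y_{j+1}=y^+$. In particular $y_{j+1}\notin\{y_j,e_0\}$, and the argument continues by induction. The condition $m_N\equiv m_\infty$ says that $y_{N-1}$ is the source of $e_\infty$, which excludes $N=1$.

Thus $y_0,y_1,\dots,y_N$ is a path from $e_0$ to $e_\infty$, with switches at the odd places. For odd $j$ the second coordinate of $s_{j-1}$ is $0$, so that of $s_j$ is $m_j\bmod\Pi$. Therefore $(y_{j-1},y_{j+1})$ is the rule at $y_j$ for the set $Z=\{i:\ord_{p_i}m_j=0\}$. By \eqref{e:rec}, the vector $(\ord_{p_i}m_j)_i$ is unchanged at a switch and changes by $\inc(e)$ at an operation $e$. It is non-negative because $m_j$ is an integer. We have obtained an accepting run with initial vector $(\ord_{p_i}n)_i$, so $\ord_3n\in E$.

\emph{Conversely, suppose that the program accepts $x$} along the nodes $y_0,\dots,y_N$. Take
$$n=u^Nz\prod p_i^{x_i},$$
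where $z$ is prime to $\Pi$ and is chosen so that $n/u\equiv\kappa(y_1)\pmod q$. By induction on $j$:
\begin{itemize}
\item $m_j$ is an integer divisible by $u^{N-j}$, and its valuations are the current counters;
\item $m_j\equiv\kappa(y_j)-\kappa(y_{j-1})\pmod q$;
\item $s_j$ is a site of $y_j$, and for odd $j$ it is the site $(\kappa(y_j),m_j\bmod \Pi)$.
\end{itemize}
Here $\nu_{s_j}m_j$ is an integer because no counter becomes negative. After a switch the second coordinate of $s$ returns to $0$, because $m_{j+1}\equiv-m_j\pmod\Pi$ for odd $j$. So $\cP$ accepts $n$, and $\ord_3n=x_1$. \qed

\section{Construction of the Thurston maps}\label{s:constr}

Fix data as in Section \ref{s:arith} and a parameter $\Delta\in\{2,3\}$. Choose a positive multiple $K$ of $100$ such that all the numbers
$$D_s=K/\nu_s\qquad(s\in\Sigma)$$
are also multiples of $100$. Thus $D_{s_\infty}=Kq$. We run $\cP$ with
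$$u=4KQ-1 .$$

\subsection{The configuration of disks}
Let $S$ be the sphere obtained from the cylinder $\CC/\ZZ$ by adding a point $O$ at $\Im z=+\infty$ and a point $I$ at $\Im z=-\infty$. We call $\Im z$ the \emph{height}. The configuration consists of the following disks.

\smallskip\noindent
{\bf Hubs.} These are the two white disks $\{\Im z\ge1\}$ and $\{\Im z\le-1\}$, with centers $O$ and $I$. Their positions are, respectively,
$$A_j=\frac j{Qu}+i\quad(j\in\ZZ/Qu),\qquad B_j=\frac jQ-i\quad(j\in\ZZ/Q).$$
A lift of $b$ leads from $A_j$ to $A_{j+1}$, and from $B_j$ to $B_{j-1}$.

\smallskip\noindent
{\bf Site disks.} For each $s\in\Sigma$ there is a thin convex black disk of degree $D_s$. Its left side is the vertical segment from $A_{us}$ to $B_s$, and it touches the hubs only at these two points. We number its positions counterclockwise by $\ZZ/D_s$, so that $A_{us}$ has number $0$ and $B_s$ has number $1$. The positions $2,\dots,D_s-1$ lie on its right side, in order of increasing height.

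\smallskip\noindent
{\bf The terminal disk.} This is a small white disk of degree $\Delta$. It touches the disk of the final site from the right, at the positions $Km_\infty,\dots,Km_\infty+\Delta-1$.

\smallskip\noindent
{\bf Leaves.} At each of the listed positions which so far lies on only one disk, we attach a very small leaf of the other color.

\smallskip
To be in general position, we displace the positions very slightly, so that no two have the same height or the same real part. The boundaries of the hubs become polygons with vertices at the positions. We arrange the picture so that:
\begin{itemize}
\item the disk of the site $s$, together with the terminal disk if $s=s_\infty$, lies within $1/(4Qu)$ of the line $\Re z=s/Q$;
\item each of $A_j$, $B_j$ has been moved by less than $1/(4Qu)$;
\item on every disk which is not a leaf, the height is strictly monotone along each arc between consecutive positions.
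\end{itemize}
Let $h:S\to\riem$ be the associated branched cover, parametrized so that the lifts of $a$ and $b$ traverse these arcs with constant vertical speed.

The terminal disk and the disk of the final site enclose $\Delta-1$ faces of degree $1$. Every other face lies between two consecutive site disks, and runs along nearly the whole right side of one of them. Hence:
\begin{equation}\label{e:degrees}
\text{every disk or face other than the terminal disk has degree $1$ or at least $4$.}
\end{equation}

\subsection{A family of coverings}
Let $X$ be the space of quadruples $x=(t,z_1,z_2,\zeta)$, where $t\in\cM$, the points $z_1\ne z_2$ lie in $h^{-1}(t)$, and $\zeta\in\CC/4\ZZ$ satisfies $\zeta\equiv z_1-z_2\pmod 1$. The projection $x\mapsto t$ is a finite covering of $\cM$. Since $\zeta\notin\ZZ$, we have a second map $X\to\cM$, given by $x\mapsto\rho=\rho(\zeta)$.

For $x\in X$ put $\mu=e^{i\pi\zeta}\neq\pm1$, so that $\rho^2=4\mu/(1+\mu)^2$. Define M\"obius maps
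$$J_1(y)=\frac{y-\rho}{y-1},\qquad J_2^{-1}(y)=\frac{2\mu(y+1)}{(1+\mu)(y+\mu)},$$
and let $J_3:\riem\to S$ be given by $J_3(y)=z_2+\frac1{2\pi i}\log y$. Writing $\mathrm{sq}(y)=y^2$, we set
$$F_x=h\circ J_3\circ\mathrm{sq}\circ J_2\circ\mathrm{sq}\circ J_1:\riem\to\riem .$$
The points of $P_\rho$ are mapped as follows:
$$\begin{array}{ccccccc}
 &J_1&\mathrm{sq}&J_2&\mathrm{sq}&J_3&h\\ \hline
\rho&0&0&-1&1&z_2&t\\
1&\infty&\infty&-\mu&\mu^2&z_1&t\\
0&\rho&\rho^2&1&1&z_2&t\\
\infty&1&1&\mu&\mu^2&z_1&t
\end{array}$$
The first squaring contributes the critical value $t$. The second contributes $h(O)=h(I)=1$, and $h$ contributes $0$, $1$ and $\infty$. So the set of critical values of $F_x$ is $P_t$. Moreover $F_x(P_\rho)=\{t\}$, and $\rho$ is a critical point.

\begin{lemma}\label{l:lift}
Let a path in $X$ from $x$ to $x'$ have images $p$ and $p'$ under the maps $t$ and $\rho$. Then $\Push(p)\circ F_x=F_{x'}\circ\Push(p')$ for a suitable representative of $\Push(p')$.
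\end{lemma}

\begin{proof}
Start with the isotopy which defines $\Push(p)$. It fixes the critical values of $h$, so it lifts to an isotopy of $S$ which fixes $O$, $I$ and drags $z_1$, $z_2$ along their paths. In the moving coordinate $J_3^{-1}$, this isotopy fixes $0,1,\infty$ and drags $\mu^2$. Its lift by $\mathrm{sq}$ fixes $\pm1$ and drags $\pm\mu$. In the moving coordinate $J_2^{-1}$, it fixes $0,1,\infty$ and drags $\rho^2$. Lifting once more by $\mathrm{sq}$, we get an isotopy which fixes $0,1,\infty$ and drags $\rho$. It keeps this property in the moving coordinate $J_1^{-1}$, because $J_1$ permutes $P_\rho$. Its end is the required map.
\end{proof}

\subsection{States}
A \emph{state} is a point $\xi\in X$ with $t=1/2$. It consists of two distinct positions $z_1,z_2$ and a value of their difference modulo $4$. By general position, $\rho(\xi)$ is off the cuts. For a state $\xi$ and $w\in G$, put
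$$F_{\xi,w}=F_\xi\circ\Push(w\,r_{\rho(\xi)}).$$
This map has critical values $P$, and it sends $P$ to the fixed critical point $1/2$. So it is a Thurston map with postcritical set $P$. If it is equivalent to a rational map, then that map belongs to $\mathcal R_4$.

Lift a loop $\gamma\in G$ to $X$, starting at $\xi$. Denote the endpoint by $\xi\gamma$, and the word of the resulting path of $\zeta$ by $\sigma_\xi(\gamma)$. Then $\sigma_\xi(\gamma\gamma')=\sigma_\xi(\gamma)\sigma_{\xi\gamma}(\gamma')$. By the definition and Lemma \ref{l:lift}, up to isotopy,
\begin{equation}\label{e:biset}
F_{\xi,w}\circ\Push(\gamma)=F_{\xi,\gamma w},\qquad \Push(\gamma)\circ F_{\xi,w}=F_{\xi\gamma,\,w\sigma_\xi(\gamma)} .
\end{equation}
Conjugation of $F_{\xi,w}$ by $\Push(\gamma)$ is therefore described by the right action
$$(\xi,w)^\gamma=\bigl(\xi\gamma,\ \gamma^{-1}w\,\sigma_\xi(\gamma)\bigr)$$
of $G$ on pairs. We call pairs in one orbit \emph{conjugate}; they define equivalent Thurston maps. Taking $\gamma=w$ gives the basic reduction:
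\begin{equation}\label{e:reduce}
(\xi,w)\ \text{ is conjugate to }\ (\xi w,\sigma_\xi(w)).
\end{equation}

When a point $z_i$ goes around a leaf, the other point stays outside that leaf. We may thus compute $\sigma$ as if $z_i$ did not move, and we will always do so.

\begin{lemma}\label{l:nonexp}
$|\sigma_\xi(\gamma)|\le1$ for every state $\xi$ and every $\gamma\in\{a^{\pm1},b^{\pm1}\}$.
\end{lemma}

\begin{proof}
Each $z_i$ moves horizontally by less than $2/Q$, so $\Re\zeta$ varies by less than $1$. If the path of $\zeta$ meets $L$, it lies in the strip $1<\Re\zeta<3$, and Lemma \ref{l:words}(d) applies. Otherwise letters are recorded only where $\Im\zeta=0$. This happens at most once, since $\Im\zeta$ is an affine function of time which does not vanish at the endpoints.
\end{proof}

\section{Classification of the twisted maps}\label{s:class}

We single out several kinds of states.
\begin{itemize}
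\item For $s\in\Sigma$, the state $\xi_s$ has $z_1=A_{us}$, $z_2=B_s$, and $\zeta$ close to $2i$.
\item A state is \emph{terminal} if $z_1$ and $z_2$ both lie on the terminal disk and $|\Re\zeta|<1/2$. We denote by $\eta_\infty$ the terminal state in which $z_1$ and $z_2$ are the positions $Km_\infty$ and $Km_\infty+1$ of the final site.
\item A state is \emph{near} if $z_1$ and $z_2$ are both positions of the final site with numbers of the form $Km_\infty+j$, $|j|\le10$. Otherwise it is \emph{far}. The states $\xi_s$ are far.
\end{itemize}
A pair $(\eta,b^l)$, where $\eta$ is terminal and $l\in\ZZ$, will also be called terminal.

Let $\eta$ be a terminal state. Along a power of $b$, both points stay on the boundary of the terminal disk. Along $b^\Delta$, they go around it once, so that $\zeta$ makes one counterclockwise turn around $0$. By Lemma \ref{l:words}(c),
\begin{equation}\label{e:terminal}
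\eta b^{j}\text{ is terminal},\qquad\sigma_\eta(b^j)\in\langle b\rangle,\qquad \eta b^\Delta=\eta,\qquad\sigma_\eta(b^\Delta)=b^2 .
\end{equation}

\subsection{Invariant curves of large multiplier}

\begin{proposition}\label{p:heavy}
The map $F_{\xi,w}$ has an invariant curve of multiplier greater than $1/2$ if and only if $(\xi,w)$ is conjugate to a terminal pair. The multiplier of such a curve is $2/\Delta$.
\end{proposition}

\begin{proof}
By Proposition \ref{p:birman}, the twist around any given curve can be conjugated to $\Push(\ell)$ with $\ell\in\{a,b,c\}$. Let $(\eta,w')$ be the corresponding conjugate of $(\xi,w)$. Take $N>0$ sufficiently divisible, so that in particular $\eta\ell^N=\eta$. By \eqref{e:biset}, the lift of $\Push(\ell^N)$ by $F_{\eta,w'}$ is $\Push(w'\sigma_\eta(\ell^N)w'^{-1})$. Comparing with \eqref{e:lifttwist}, we see that the curve is invariant with multiplier $\lambda>0$ if and only if
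\begin{equation}\label{e:inv}
w'\,\sigma_\eta(\ell^N)\,w'^{-1}=\ell^{\lambda N}.
\end{equation}
For a terminal pair, \eqref{e:terminal} shows that this holds with $\ell=b$ and $\lambda=2/\Delta$.

Conversely, assume \eqref{e:inv} with $\lambda>1/2$. To find the conjugacy class of $\sigma_\eta(\ell^N)$, we may shrink $\ell$ to a small circle around $0$, $1$ or $\infty$. The points $z_1$ and $z_2$ then circle around two centers $o_1$ and $o_2$. There are four cases.

\smallskip\noindent
{\bf Case I:} $o_1\ne o_2$, and neither is $O$ or $I$. Then $\zeta$ stays close to a non-integer point, and $\sigma_\eta(\ell^N)=1$.

\smallskip\noindent
{\bf Case II:} $o_1\ne o_2$, and at least one of them is $O$ or $I$. Then $|\Im\zeta|$ is large, and $\Re\zeta$ changes by at most $N/(Qu)+N/Q$. By Lemma \ref{l:words}(e), $\sigma_\eta(\ell^N)$ is conjugate to $a^j$ with $|j|\le N/2$.

\smallskip\noindent
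{\bf Case III:} $o_1=o_2\in\{O,I\}$. Here $\ell=b$, and we use the original loop. The two points run along the boundary of one hub, a fixed number of positions apart. So $\Re\zeta$ avoids the integers, and $\sigma_\eta(\ell^N)=1$ by Lemma \ref{l:words}(d).

\smallskip\noindent
{\bf Case IV:} $o_1=o_2\notin\{O,I\}$. Let $d\ge2$ be the local degree of $h$ at this point. Then $\zeta$ makes $N/d$ small counterclockwise turns around an integer $j$. By Lemma \ref{l:words}, $\sigma_\eta(\ell^N)$ is trivial if $j\equiv2\pmod4$, is conjugate to $c^{N/d}$ if $j$ is odd, and is conjugate to $b^{2N/d}$ if $j\equiv0\pmod4$.

\smallskip
Non-zero powers of $a$, $b$, $c$ are conjugate only when they are equal. Since $\lambda>1/2$, we must be in Case IV with $j\equiv0\pmod 4$, $\ell=b$ and $d<4$. By \eqref{e:degrees}, $o_1$ is the center of the terminal disk. Hence $\eta$ is terminal and $\lambda=2/\Delta$. Now \eqref{e:terminal} and \eqref{e:inv} say that $w'$ commutes with a non-trivial power of $b$. As $G$ is free, $w'$ is a power of $b$.
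\end{proof}

\subsection{Far states}

\begin{proposition}\label{p:far}
If $\xi$ is far and $|w|\le1$, then $(\xi,w)$ is not conjugate to a terminal pair.
\end{proposition}

\begin{proof}
Suppose that $(\eta,b^l)^\gamma=(\xi,w)$, and choose the terminal pair and $\gamma$ so that $|\gamma|$ is minimal. By \eqref{e:terminal}, conjugation by $b^{\pm1}$ takes terminal pairs to terminal pairs. Hence the reduced word $\gamma$ does not begin with $b^{\pm1}$. We have
\begin{equation}\label{e:conj}
\sigma_\eta(\gamma)=b^{-l}\gamma w .
\end{equation}

Read $\gamma$ letter by letter, starting at $\eta$, until the state first becomes far. During this time $\Re\zeta$ stays close to $0$. A letter $b^{\pm1}$ permutes the positions $Km_\infty+j$ with $0\le j<\Delta$, and fixes the others with $|j|\le 10$, since they lie on white leaves. A letter $a^{\pm1}$ moves both points one position up, or both one position down, along the right side of the site disk. It preserves the sign of $\Im\zeta$, so it contributes nothing to $\sigma_\eta(\gamma)$.

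One of the points has to get from $0\le j\le2$ to $|j|=11$, which takes at least $9$ letters $a^{\pm1}$. By Lemma \ref{l:nonexp},
$$|\sigma_\eta(\gamma)|\le|\gamma|-9 .$$
In particular $|\gamma|\ge9$. The reduced form of $\gamma w$ therefore begins with $a^{\pm1}$, and it has length at least $|\gamma|-1$. Multiplying it by $b^{-l}$ on the left causes no cancellation. This contradicts \eqref{e:conj}.
\end{proof}

\subsection{Lifting a twist executes the procedure}

\begin{proposition}\label{p:run}
If $\cP$ accepts $n$, then $(\xi_0,b^n)$ is conjugate to $(\eta_\infty,b^l)$ for some $l\in\ZZ$. If $\cP$ rejects $n$, then $(\xi_0,b^n)$ is conjugate to a pair $(\xi,w)$ with $\xi$ far and $|w|\le1$.
\end{proposition}

\begin{proof}
We follow one round of $\cP$, starting with the values $s$ and $n$, and apply \eqref{e:reduce} to the pair $(\xi_s,b^n)$. If $n=0$, then $\cP$ rejects, and the pair already has the required form. Assume that $n\ne0$.

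The loop $b^n$ moves $z_1$ along the upper hub to $A_{us+n}$, and $z_2$ along the lower hub to $B_{s-n}$. By Lemma \ref{l:words}(b), $\sigma_{\xi_s}(b^n)=a^j$ for some $j$. The new positions lie on a common black disk if and only if
$$us+n\equiv us'\pmod{Qu}\quad\text{and}\quad s-n\equiv s'\pmod Q$$
for some $s'\in\Sigma$. The first congruence means that $n=um$ and $s'=s+m$. The second follows from it, because $u\equiv-1\pmod Q$. So the positions lie on a common black disk exactly when $\cP$ passes steps (1) and (2).

Suppose that they do not, and apply \eqref{e:reduce} again. Along $a^j$ the two points stay on different black disks, so the resulting state is far. If both disks are leaves, the points do not move. Otherwise their real parts remain distinct, and $\zeta$ stays in a strip between consecutive integers. By Lemma \ref{l:words}(d), the resulting word has length at most $1$, as required.

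Suppose now that $n=um$ and $s'=s+m\in\Sigma$. Along $b^n$, up to the small displacement of the positions, $\Re\zeta$ increases by
\begin{equation}\label{e:sum}
\frac n{Qu}+\frac nQ=\frac{m(1+u)}Q=4Km .
\end{equation}
The new pair is therefore $(\xi_{s'},a^{Km})$. Apply \eqref{e:reduce} to it. The points move along the disk of the site $s'$ from the positions $0$ and $1$ to the positions $Km$ and $Km+1$. By Lemma \ref{l:words}(c), the resulting word is a power of $b$. There are three possibilities.

\smallskip\noindent
{\bf Case I:} $s'=s_\infty$ and $m\equiv m_\infty\pmod q$. Then $\cP$ accepts. Since $D_{s_\infty}=Kq$, the new state is $\eta_\infty$.

\smallskip\noindent
{\bf Case II:} $\nu_{s'}m=Km/D_{s'}$ is an integer. Both points make $\nu_{s'}m$ full turns around the site disk, and $\zeta$ makes the same number of turns around $0$. The new pair is $(\xi_{s'},b^{2\nu_{s'}m})$. These are the values with which $\cP$ begins its next round.

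\smallskip\noindent
{\bf Case III:} neither of the above holds. Then $\cP$ rejects. The residue of $Km$ modulo $D_{s'}$ is a non-zero multiple of $100$. If $s'=s_\infty$, it is a multiple of $K$ other than $Km_\infty$. So the new state $\xi$ is far, and both of its positions lie on white leaves. A power of $b$ does not move them, and one more application of \eqref{e:reduce} gives $(\xi,1)$.

\smallskip
Since $\cP$ halts, the proposition follows by induction on the number of rounds.
\end{proof}

\section{Undecidability of the twisting problem and of geometrization}

Let $F=F_{\xi_0,1}$, and let $\delta$ be the curve which surrounds the segment $[1/2,1]$, so that $T_\delta=\Push(b)$. By \eqref{e:biset},
$$T_\delta^n\circ F\simeq F\circ T_\delta^n=F_{\xi_0,b^n}.$$

\begin{theorem}\label{t:realize}
In the construction of Section \ref{s:constr}, the map $F$ is equivalent to a map in $\mathcal R_4$. Moreover:
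\begin{enumerate}
\item If $\Delta=3$, then all the maps $F_{\xi,w}$ are equivalent to maps in $\mathcal R_4$, and $T_\delta^n\circ F\simeq F_{\eta_\infty,1}$ if and only if $\cP$ accepts $n$.
\item If $\Delta=2$, then $T_\delta^n\circ F$ is obstructed if and only if $\cP$ accepts $n$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Propositions \ref{p:heavy}, \ref{p:far} and \ref{p:run}, the map $T_\delta^n\circ F$ has an invariant curve of multiplier $2/\Delta$ if $\cP$ accepts $n$. If $\cP$ rejects $n$, it has no invariant curve of multiplier greater than $1/2$. With Thurston's Theorem, this proves (2). Since $\cP$ rejects $0$, it also proves that $F$ is unobstructed in both cases.

Let $\Delta=3$. By Proposition \ref{p:heavy}, no invariant curve of any $F_{\xi,w}$ has multiplier greater than $2/3$, so all these maps are equivalent to rational maps. By \eqref{e:terminal},
$$(\eta_\infty,b^l)^{b^3}=(\eta_\infty,b^{l-1}).$$
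Hence all the pairs $(\eta_\infty,b^l)$ are conjugate, and $T_\delta^n\circ F\simeq F_{\eta_\infty,1}$ for every accepted $n$. For a rejected $n$ the two maps are inequivalent, because only $F_{\eta_\infty,1}$ has an invariant curve of multiplier $2/3$.
\end{proof}

\begin{proof}[Proof of Main Theorem III]
The implications (b)$\Rightarrow$(a) and (c)$\Rightarrow$(a) follow from Theorem \ref{t:bby}, by testing the integers $n$ one at a time.

Suppose that $E$ is recursively enumerable. Take the data given by Theorem \ref{t:arith}. Theorem \ref{t:realize} with $\Delta=3$ gives (b), where $f\simeq F$, $g\simeq F_{\eta_\infty,1}$, and $\delta$ is carried over to $f$ by the equivalence. With $\Delta=2$ it gives (c).

Each step of the construction is effective. The data are computed in Section \ref{s:arith}, and the disks can be drawn as polygons with rational vertices. The maps $F$ and $F_{\eta_\infty,1}$ are compositions of $h$ with two squarings, explicit M\"obius maps, and a push along an explicit path. So PL representatives of these maps, and of $\delta$, can be computed.
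\end{proof}

\begin{proof}[Proof of Main Theorems I and II]
Given a Turing machine, let $E=\NN$ if it halts and $E=\emptyset$ if it does not. An algorithm which enumerates $E$ can be computed from the machine. Apply Theorems \ref{t:arith} and \ref{t:realize}. For $\Delta=3$, all the twisted maps are geometrizable, and one of them is equivalent to $F_{\eta_\infty,1}$ if and only if the machine halts. For $\Delta=2$, all the twisted maps are geometrizable if and only if the machine does not halt. An algorithm for either problem would thus solve the halting problem.
\end{proof}

We note two consequences. The first stands in contrast with the theorem of Fathi quoted in the introduction.

\begin{corollary}
Among the pairs $(f,\delta)$ with $f\in\mathcal R_4$ for which some $T_\delta^n\circ f$ is obstructed, the least such $|n|$ is not bounded by any computable function of $(f,\delta)$.
\end{corollary}

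\begin{proof}
Such a bound, together with Theorem \ref{t:bby}, would contradict Main Theorem II.
\end{proof}

The second shows that undecidability is present in a single twist family, so that it does not depend on letting the degree grow.

\begin{corollary}
There exist $f,g\in\mathcal R_4$ and a curve $\delta$ such that the set
$$W=\{n\in\ZZ: T_\delta^n\circ f\simeq g\}$$
has the following properties. No algorithm decides whether $W$ meets a given arithmetic progression. No finite automaton recognizes $W$ from the sign and the digits of $n$, in any base. The same holds for the set of obstructed twists of a suitable map in $\mathcal R_4$.
\end{corollary}

\begin{proof}
Apply Main Theorem III to a recursively enumerable set $E$ which is not recursive. A number $e$ belongs to $E$ if and only if $W$ meets one of the two progressions $\pm3^e+3^{e+1}\ZZ$. This proves the first property. It implies the second, because arithmetic progressions are recognized by finite automata in every base, and emptiness of the intersection of two regular languages is decidable.
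\end{proof}

\section{Concluding remarks}

The algorithms of \cite{BBY,SY,BD,RSY} classify any single Thurston map, and the linear algebra of \cite{SY} extends this to all of its twists around an invariant multicurve. Our results show that invariance cannot be dropped, even for one curve on a sphere with four marked points. The curve $\delta$ used here crosses its own pullback, and this is what allows the residue of one exponent to control the multiplier of the next.

We have not settled the case of polynomials, for which Hubbard asked his original question. Our counters can be increased because of formula \eqref{e:sum}, in which the rotations around the two hubs add up and produce the numerator $K$. This reflects the presence of two isotopic preimages of one curve. For a topological polynomial, distinct preimages of a curve bound disjoint disks in the plane, so non-trivial ones are never isotopic, and lifting can only divide the exponent of a twist. We are left with the question:

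\medskip\noindent
{\sl Is there an algorithm which, given postcritically finite polynomials $f$, $g$ and a curve $\delta$, decides whether $T_\delta^n\circ f\simeq g$ for some $n$?}

\medskip\noindent
The degrees of our maps are also enormous. It would be interesting to know the least degree in which a twisting problem can fail to have an answer given by a finite automaton.

\end{document}
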